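# Asymptotics for Toeplitz determinants: symbols with arbitrary gaps and arbitrary potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the term of order $n$ in the logarithm of the $n\times n$ Toeplitz determinant with symbol $e^{-nV}d\mu$. Here $V$ is any lower semicontinuous potential and $\mu$ is any finite measure for which our formula does not read $\infty-\infty$. The symbol may vanish, or be exponentially small, on infinitely many arcs. For the Cantor measure, which belongs to the excluded case, we find a term of order $n\ln n$ whose coefficient involves the dimension of harmonic measure. As applications, we prove bulk universality in measure for unitary ensembles whose equilibrium measure has finite entropy, and we show that a regular compact subset of the line has bounded Widom factors if and only if it is a Parreau–Widom set.

## 1 Introduction

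Let $\mathbb T$ be the unit circle and $m$ its normalized Lebesgue measure. The Toeplitz determinants of a finite positive measure $\mu$ on $\mathbb T$ are
$$
D_n(\mu)=\det\Big(\int z^{k-j}d\mu\Big)_{j,k=0}^{n-1}=\frac1{n!}\int|\Delta(z)|^2d\mu^n(z)=\prod_{k=0}^{n-1}\|P_k\|_{L^2(\mu)}^2, \tag{1.1}
$$
where $\Delta(z)=\prod_{i<j}(z_i-z_j)$ and the $P_k$ are the monic orthogonal polynomials. The last two expressions also define $D_n(\mu)$ for measures in the plane. On the real line they give Hankel determinants.

If $d\mu=f\,dm+d\mu_s$ with $\mu_s$ singular, the theorem of Szegő and Verblunsky [Si] states that
$$
\lim_{n\to\infty}\frac1n\ln D_n(\mu)=\int\ln f\,dm. \tag{1.2}
$$
No hypothesis on $\mu$ is needed, but both sides equal $-\infty$ as soon as the symbol has a gap. For a smooth, positive, even symbol $f$ on the arc $\{e^{i\theta}:|\theta|\le\theta_0\}$, Widom [W2] found
$$
\ln D_n=n^2\ln\sin\frac{\theta_0}2+n\int\ln f\,d\omega-\frac14\ln n+\text{const}+o(1), \tag{1.3}
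$$
where $\omega$ is the equilibrium measure of the arc. Charlier and Claeys [CC1] showed, for analytic $f$, that (1.3) survives when the gap is filled with $sf$, provided that $s\le e^{-x_cn}$ with $x_c=-2\ln\tan(\theta_0/4)$. Larger $s$ are considered in [BDIK, CC2], and analytic potentials with several cuts in [DKMVZ, BG].

Outside the analytic setting, the term of order $n$ is known when the equilibrium measure has a sufficiently regular density on finitely many intervals [T, LS]. For fixed weights, the norms in (1.1) have almost periodic asymptotics on finitely many arcs [W1] and on homogeneous sets [PY]. On Parreau–Widom sets they are known up to bounded factors [Ch], and on general sets there is a lower bound [Al]. Rough symbols without gaps are studied in [BD].

Our aim is a version of the first two terms of (1.3) which is as general as (1.2). Let $V:\mathbb T\to(-\infty,+\infty]$ be lower semicontinuous and finite on a set of positive capacity. Write
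$$
U^\nu(z)=\int\ln\frac1{|z-z'|}\,d\nu(z'),\qquad I(\nu)=\int U^\nu d\nu .
$$
The equilibrium measure $\omega$ is the probability measure minimizing $I(\nu)+\int Vd\nu$, and we denote the minimum by $I_V$. By [ST, Theorems I.1.3 and I.4.3], $U^\omega$ is bounded on $\mathbb T$, and the function
$$
\zeta=\max(\ell-2U^\omega-V,\,0),\qquad \ell=I_V+I(\omega), \tag{1.4}
$$
vanishes outside a set of capacity zero. Three quantities enter the result.

- The entropy $\mathrm{Ent}(\omega)\in[0,\infty]$ is $\int u\ln u\,dm$ if $d\omega=u\,dm$, and $+\infty$ if $\omega$ is not absolutely continuous.
- The Szegő integral is $\mathrm{Sz}(\mu)=\int\ln w\,d\omega\in[-\infty,\infty)$, where $w\,d\omega$ is the part of $\mu$ which is absolutely continuous with respect to $\omega$.
- The Blaschke sum $\mathrm B(\mu)\in[0,\infty]$ is the sum of $\zeta$ over the atoms of $\mu$. We set $\mathrm B(\mu)=+\infty$ if the non-atomic part of $\mu$ charges $\{\zeta>0\}$. For absolutely continuous $\mu$ we have $\mathrm B(\mu)=0$.

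**Theorem 1.1.** *For every such $V$ and every finite positive measure $\mu$ on $\mathbb T$,*
$$
\lim_{n\to\infty}\frac1n\Big(\ln D_n(e^{-nV}\mu)+n^2I_V\Big)=\mathrm{Ent}(\omega)+\mathrm{Sz}(\mu)+\mathrm B(\mu), \tag{1.5}
$$
*unless the right hand side is of the form $\infty-\infty$. In particular, if $\mathrm{Ent}(\omega)<\infty$, $0\le f\in L^1(m)$ and $\ln f\in L^1(\omega)$, then*
$$
\ln D_n(e^{-nV}f\,dm)=-n^2I_V+n\int\ln f\,d\omega+o(n). \tag{1.6}
$$

A fixed symbol with support $E$ corresponds to $V=0$ on $E$ and $V=+\infty$ elsewhere. Then $\omega=\omega_E$ is the equilibrium measure of $E$, $I_V=-\ln\operatorname{cap}E$, and $\zeta=2G$ on $E$, where $G=I(\omega_E)-U^{\omega_E}$ is the Green function with pole at infinity. The set $E$ is called regular if $G=0$ on $E$.

**Corollary 1.2.** *Let $E\subsetneq\mathbb T$ be closed and regular, and let $g_j$ be the maximum of $G$ on the $j$-th gap. Then $\mathrm{Ent}(\omega_E)=\sum_jg_j$. Suppose that this sum is finite, and put $x_c=2\max_jg_j$. Let $0\le f\in L^1(m)$ with $\ln f\in L^1(\omega_E)$, and let $f_s$ equal $f$ on $E$ and $sf$ on the gaps. Then, uniformly for $0\le s\le e^{-x_cn}$,*
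$$
\ln D_n(f_s\,dm)=n^2\ln\operatorname{cap}E+n\int\ln f\,d\omega_E+o(n). \tag{1.7}
$$
*The value of $x_c$ is sharp: for $f=1$ and $s=e^{-xn}$ with $0<x<x_c$, we have $\liminf n^{-2}\ln D_n>\ln\operatorname{cap}E$.*

For one arc, $x_c$ is the threshold of [CC1].

**Remark 1.3.** Our precision is lower than that of (1.3), and we do not obtain logarithmic or constant terms. In this generality $o(n)$ cannot be improved, since the convergence in (1.2) can already be arbitrarily slow.

**Remark 1.4.** Let $V$ be lower semicontinuous on $\mathbb R$, with $V(x)-\ln(1+x^2)\to+\infty$ as $|x|\to\infty$. The substitution $z=\frac{1+ix}{1-ix}$ turns the Hankel determinant of $e^{-nV}d\mu$ into $2^{-n(n-1)}$ times the Toeplitz determinant with potential $V-\ln(1+x^2)$ and measure $d\mu/(1+x^2)$. Our results thus carry over to the line. For instance, (1.6) holds for the weight $e^{-nV}f\,dx$ with $\ln f$ replaced by $\ln(2\pi f)$.

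The standard example of the case $\infty-\infty$ is the Cantor measure. It is singular with respect to the equilibrium measure of its support [MV], and the latter has infinite entropy. Here the expansion takes a different form.

**Theorem 1.5.** *Let $E\subset[0,1]$ be the middle third Cantor set and $\mu$ the Cantor measure. As $n\to\infty$,*
$$
\ln D_n(\mu)=n^2\ln\operatorname{cap}E+\gamma\,n\ln n+O(n),\qquad \gamma=\frac{1-\dim E}{\dim\omega_E}, \tag{1.8}
$$
*where $\dim$ denotes Hausdorff dimension.*

Since $\dim\omega_E\le\dim E=\ln2/\ln3$, we have $\gamma>0.58$. By (1.1), the geometric mean of $\|P_k\|/(\operatorname{cap}E)^k$ over $k<n$ is comparable to $n^{\gamma/2}$. These ratios, which were studied by Krüger and Simon [KS], are therefore unbounded. In particular they are not asymptotically almost periodic, in contrast with [W1, PY].

### Application 1: unitary ensembles with rough potentials

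Let $\mathbb P_n$ be the probability measure on $n$ points $z_j=e^{2\pi ix_j}$ which is proportional to
$$
|\Delta(z)|^2\prod_{j=1}^ne^{-nV(z_j)}f(z_j)\,dm(z_j).
$$
The Circular Unitary Ensemble (CUE) is the case $V=0$, $f=1$. We identify $\mathbb T$ with $\mathbb R/\mathbb Z$, and let $\Lambda$ be the distribution function of $\omega$, normalized by $\Lambda(0)=0$ and $\Lambda(x+1)=\Lambda(x)+1$.

**Theorem 1.6.** *Under the hypotheses of (1.6), $\mathbb P_n$ can be coupled with CUE eigenangles $t_1,\dots,t_n\in\mathbb R/\mathbb Z$ so that*
$$
\mathbb E\,\Big\|\sum_j\delta_{\Lambda(x_j)}-\sum_j\delta_{t_j}\Big\|_{\rm TV}=o(n). \tag{1.9}
$$
*Consequently the law of $\{nu(x)(x_j-x)\}_j$, viewed as a function of $x$, converges in $\omega$-measure to the sine process. The entropy hypothesis holds whenever $V$ is absolutely continuous with $V'\in L^2$.*

Thus, after unfolding, all but $o(n)$ eigenvalues coincide with those of a CUE matrix. Levin and Lubinsky [LL] proved universality for varying weights at points near which $V'$ and $u$ are continuous and $u>0$. Our conclusion holds in measure rather than pointwise, like that of [Lu] for fixed weights. In return it covers all Lipschitz potentials, as well as discontinuous ones for which $\omega$ has nowhere dense support.

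### Application 2: Chebyshev polynomials

Let $E\subset\mathbb C$ be a regular compact set, and $G$ the Green function of the unbounded component of its complement. The Widom factors and the Parreau–Widom sum of $E$ are
$$
W_n(E)=\frac{\min\{\|P\|_{L^\infty(E)}:P\text{ monic of degree }n\}}{(\operatorname{cap}E)^n},\qquad \mathrm{PW}(E)=\sum_{\nabla G(c)=0}G(c),
$$
with critical points counted according to multiplicity. Christiansen, Simon and Zinchenko [CSZ1] proved that $W_n(E)\le2e^{\mathrm{PW}(E)}$ for regular $E\subset\mathbb R$. The converse, that bounded Widom factors force $\mathrm{PW}(E)<\infty$, was obtained in [CSYZ] under a rational independence assumption on harmonic measures. The general case, and the Cantor set in particular, were left open [CSZ1, CSYZ, CSZ2], and we know of no later solution.

**Theorem 1.7.** *For every regular compact set $E\subset\mathbb C$,*
$$
\liminf_{n\to\infty}\big(W_1(E)\cdots W_n(E)\big)^{1/n}\ge e^{\mathrm{PW}(E)/2}. \tag{1.10}
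$$
*Hence a regular compact set $E\subset\mathbb R$ has bounded Widom factors if and only if $\mathrm{PW}(E)<\infty$.*

For the Cantor set, Theorem 1.5 gives the rate $(W_1\cdots W_n)^{1/n}\ge c\,n^{\gamma/2}$. A polynomial upper bound is due to Andrievskii [An]. Some averaging over $n$ is necessary, since $W_{2^k}$ is constant for the Julia sets of $z^2-\lambda$, $\lambda>2$.

### Outline

In Section 2 we bound $D_n$ from below by transporting the CUE with the quantile map of $\omega$. Smooth transport maps are a known tool for log-gases [Sh, BFG]; here the map may have a dense set of jumps. Section 3 contains the matching upper bound. Its key step writes the integrand of (1.1) exactly as a geometric mean of Cauchy determinants with random nodes. Placing nodes at quantiles is classical in weighted approximation [T]. In Section 4 we deduce Theorems 1.1, 1.6, 1.7 and Corollary 1.2. Section 5 treats the Cantor measure.

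Throughout, $e(x)=e^{2\pi ix}$ and $\langle x\rangle=|1-e(x)|=2|\sin\pi x|$. Note that $\int_0^1\ln\langle x\rangle\,dx=0$.

## 2 A lower bound for Toeplitz determinants

### 2.1 Comparison with the CUE

Let $q:\mathbb R/\mathbb Z\to\mathbb C$ be a bounded Borel map, and suppose that the image $\omega$ of Lebesgue measure under $q$ has finite energy. Define
$$
S(h)=\int_0^1\ln\frac{\langle h\rangle}{|q(t+h)-q(t)|}\,dt,\qquad F_n(h)=\frac{\sin^2\pi nh}{n\sin^2\pi h}.
$$
The function $S$ is even and integrable, and $\int_0^1S=I(\omega)$. Since $F_n$ is the Fejér kernel,
$$
\liminf_{n\to\infty}\int_0^1F_nS\ge\liminf_{h\to0}S(h). \tag{2.1}
$$

**Proposition 2.1.** *If $g\ge0$ and $g,\ln g\in L^1(\omega)$, then*
$$
\ln D_n(g\,\omega)\ge-n^2I(\omega)+n\int\ln g\,d\omega+n\int_0^1F_nS. \tag{2.2}
$$

*Proof.* Put $R(t,t')=\ln\big(|q(t)-q(t')|/\langle t-t'\rangle\big)$. By (1.1),
$$
D_n(g\,\omega)=\mathbb E_{\rm CUE}\exp\Big(\sum_i\ln g(q(t_i))+\sum_{i\ne j}R(t_i,t_j)\Big). \tag{2.3}
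$$
The one-point and two-point correlation functions of the CUE are $n$ and $n^2-nF_n(t-t')$. Hence the exponent in (2.3) has expectation equal to the right hand side of (2.2). Now apply Jensen's inequality. ∎

### 2.2 The quantile map

Let $\omega$ be a probability measure of finite energy on $\mathbb T$. It has no atoms, so $\Lambda$ is continuous. The function $Q(t)=\inf\{x:\Lambda(x)\ge t\}$ is strictly increasing, satisfies $\Lambda(Q(t))=t$ and $Q(t+1)=Q(t)+1$, and maps Lebesgue measure to $\omega$. On the circle we always take $q=e\circ Q$.

**Lemma 2.2.** *We have $S(h)\to\mathrm{Ent}(\omega)\in[0,\infty]$ as $h\to0$.*

*Proof.* At $\omega$-almost every point, $\Lambda'$ exists in $(0,\infty]$. It is infinite almost everywhere with respect to the singular part of $\omega$. Since $\Lambda\circ Q$ is the identity, $Q'=1/(\Lambda'\circ Q)$ almost everywhere. As $\int_0^1Q'\le1$, it follows in all cases that
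$$
\mathrm{Ent}(\omega)=-\int_0^1\ln Q'\,dt.
$$
For $0<h\le1/2$, the function $\delta_h(t)=Q(t+h)-Q(t)$ has mean $h$. It stays away from $1$ because $\Lambda$ is uniformly continuous. Hence $\ln\langle\delta_h\rangle=\ln(2\pi\delta_h)+O(\delta_h)$, and
$$
S(h)=-\int_0^1\ln\frac{\delta_h}{h}\,dt+O(h).
$$
Since $\delta_h(t)\ge\int_t^{t+h}Q'$, Jensen's inequality gives $S(h)\le\mathrm{Ent}(\omega)+O(h)$.

Conversely, $\delta_h/h\to Q'$ almost everywhere, and $\delta_h/h$ has mean $1$. So the positive parts of $\ln(\delta_h/h)$ are uniformly integrable. Fatou's lemma for the negative parts gives $\liminf S(h)\ge\mathrm{Ent}(\omega)$. ∎

## 3 An upper bound for Toeplitz determinants

**Proposition 3.1.** *Let $d\omega=u\,dm$ be a probability measure with finite entropy and with $U^\omega$ bounded on $\mathbb T$. For every finite positive measure $d\mu=f\,dm+d\mu_s$,*
$$
\limsup_{n\to\infty}\frac1n\Big(\ln D_n(e^{2nU^\omega}\mu)-n^2I(\omega)\Big)\le\int\ln f\,d\omega .
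$$

We regard $\mu$ and $\omega$ as periodic measures on $\mathbb R$, and abbreviate $\Delta(e(x_1),\dots,e(x_n))$ to $\Delta(x)$. In this section $C$ denotes absolute constants.

### 3.1 Random nodes

Fix an integer $L\ge2$. For $n\ge L^2$, choose integers $0=n_0<n_1<\dots<n_p=n$ such that each block length $L_a=n_a-n_{a-1}$ is $L$ or $L+1$. Let $\tau,\alpha_1,\dots,\alpha_p$ be independent and uniform on $[0,1)$. For integers $n_{a-1}\le j<n_a$, put
$$
t_j=\tau+\frac{j+\alpha_a}n,\qquad y_j=Q(t_j),\qquad \rho_j=\operatorname{dist}\big(j+\alpha_a,\{n_{a-1},n_a\}\big).
$$
Define a random $1$-periodic function $\phi$ by
$$
\phi(\tau+v/n)=\langle v-\alpha_a\rangle,\qquad n_{a-1}\le v<n_a .
$$
Finally, let $\Phi_\rho(v)=\langle v\rangle$ for $|v|<\rho$ and $\Phi_\rho(v)=2$ for $|v|\ge\rho$. We will use three properties.

(a) Modulo $1$, $y_j$ has law $\omega$ and is independent of $\rho_j$. Indeed, $t_j$ is uniform modulo $1$ given $\alpha_a$.

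(b) $\mathbb E\ln\phi(t)=0$ for every $t$, as one sees by conditioning on $\tau$.

(c) $\phi(t_j+v/n)\le\Phi_{\rho_j}(v)$ for every real $v$.

**Lemma 3.2.** *As $n\to\infty$ with $L$ fixed,*
$$
\mathbb E\ln|\Delta(y)|^2\ge-n^2I(\omega)+n\ln n+n\,\mathrm{Ent}(\omega)-Cn\frac{\ln L}L-o(n).
$$

*Proof.* Let $\Sigma(h)=\int_0^1\ln\langle Q(t+h)-Q(t)\rangle dt=\ln\langle h\rangle-S(h)$. Its mean is $-I(\omega)$. Given $\tau$, different blocks are independent, and the points $t_j$ of a block have intensity $n\,dt$ on it. Block $a$ contains $L_a-|k|$ ordered pairs with difference $k/n$. Averaging over $\tau$, we obtain
$$
\mathbb E\ln|\Delta(y)|^2=-n^2I(\omega)+\sum_{a=1}^p\Big[\sum_{0<|k|<L_a}(L_a-|k|)\,\Sigma\Big(\frac kn\Big)-\int_{-L_a}^{L_a}(L_a-|v|)\,\Sigma\Big(\frac vn\Big)dv\Big].
$$
By Lemma 2.2, uniformly for $0<|v|\le L+1$,
$$
\Sigma(v/n)=\ln|v|+\ln2\pi-\ln n-\mathrm{Ent}(\omega)+o(1).
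$$
In the bracket, the weights of the sum total $L_a^2-L_a$ and those of the integral total $L_a^2$. The bracket therefore equals $L_a(\ln n+\mathrm{Ent}(\omega))+\varepsilon(L_a)+o(1)$, where
$$
\varepsilon(L)=2\sum_{k=1}^{L-1}(L-k)\ln k-L^2\ln L+\frac32L^2-L\ln2\pi .
$$
The sum here is $\ln\prod_{j<L}j!$. The expansion of Barnes' function gives $\varepsilon(L)=-\frac16\ln L+O(1)$. Since $p\le n/L$, the lemma follows. ∎

### 3.2 A geometric mean of Cauchy determinants

Define the random functions
$$
k_j(x)=\frac{\phi(\Lambda(x))}{e(x)-e(y_j)},\qquad j=0,\dots,n-1.
$$
For fixed $x_1,\dots,x_n$, Cauchy's determinant formula gives, almost surely,
$$
|\det k_j(x_i)|=|\Delta(x)|\,|\Delta(y)|\prod_i\frac{\phi(\Lambda(x_i))}{\prod_j\langle x_i-y_j\rangle}.
$$
Take logarithms and expectations. By (a) and (b), we get the exact identity
$$
\ln|\Delta(x)|^2+2n\sum_iU^\omega(x_i)=\mathbb E\ln|\det k_j(x_i)|^2-\mathbb E\ln|\Delta(y)|^2. \tag{3.1}
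$$
The numerator $\phi\circ\Lambda$ has no effect on this identity. Its role is to cancel the poles. By (c) and $\Lambda(y_j)=t_j$, we have $\|k_j\|^2_{L^2(\mu)}\le nA_n(y_j,\rho_j)$ almost surely, where
$$
A_n(y,\rho)=\frac1n\int_{y-1/2}^{y+1/2}\frac{\Phi_\rho\big(n(\Lambda(x)-\Lambda(y))\big)^2}{\langle x-y\rangle^2}\,d\mu(x).
$$
Let $M\mu(y)=\sup_{r>0}\mu([y-r,y+r])/(2r)$ be the maximal function of $\mu$.

**Lemma 3.3.** *For $\omega$-almost every $y$ and every $\rho>0$,*
$$
A_n(y,\rho)\le C(1+\rho^{-1})\,M\omega(y)\,M\mu(y),\qquad \limsup_{n\to\infty}A_n(y,\rho)\le(1+\rho^{-1})\,u(y)f(y).
$$
*Moreover, $\ln_+M\omega$ and $\ln_+M\mu$ belong to $L^1(\omega)$.*

*Proof.* For $\omega$-almost every $y$, both maximal functions are finite, $\Lambda'(y)=u(y)>0$, and the distribution function of $\mu$ has derivative $f(y)$. Fix such a point $y$, and let $\mu_n(\cdot)=n\mu(y+\cdot/n)$. Then
$$
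A_n(y,\rho)=\int_{|v|\le n/2}\frac{\Phi_\rho\big(n(\Lambda(y+v/n)-\Lambda(y))\big)^2}{n^2\langle v/n\rangle^2}\,d\mu_n(v).
$$
Put $b=\max(2\pi,2/\rho)$. We have
$$
\Phi_\rho(v)\le\min(2,b|v|),\qquad n|\Lambda(y+v/n)-\Lambda(y)|\le2M\omega(y)|v|,\qquad n\langle v/n\rangle\ge4|v|.
$$
So the integrand is at most $\frac14\min(b^2M\omega(y)^2,v^{-2})$. The $\mu_n$-integral of an even function which decreases in $|v|$ is at most $M\mu(y)$ times its Lebesgue integral. This proves the first bound. It also shows that large $|v|$ contribute uniformly little.

Now $\mu_n\to f(y)\,dv$ vaguely, and the argument of $\Phi_\rho$ tends to $u(y)v$ locally uniformly. The integrands are uniformly bounded, and converge locally uniformly away from the three points $0,\pm\rho/u(y)$. Hence
$$
A_n(y,\rho)\to u(y)f(y)\int_{\mathbb R}\frac{\Phi_\rho(v)^2}{4\pi^2v^2}\,dv .
$$
The last integral is at most $\int\frac{\sin^2\pi v}{\pi^2v^2}dv+\frac2{\pi^2\rho}\le1+\rho^{-1}$.

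Finally, $(M\mu)^{1/2}\in L^1(m)$ by the weak type maximal inequality. Apply Young's inequality $u\beta\le u\ln u+e^{\beta-1}$ with $\beta=\frac12\ln_+M\mu$. Since $\mathrm{Ent}(\omega)<\infty$, it gives $\ln_+M\mu\in L^1(\omega)$. The same argument applies to $M\omega$. ∎

### 3.3 Proof of Proposition 3.1

Fix $\delta>0$, and put
$$
\Psi(x)=|\det k_j(x_i)|^2,\qquad \Pi=\prod_jn\big(A_n(y_j,\rho_j)+\delta\big).
$$
By Lemma 3.3, $\ln\Pi$ is integrable. Andréief's identity and Hadamard's inequality give, almost surely,
$$
\frac1{n!}\int\Psi\,d\mu^n=\det\Big(\int k_j\overline{k_l}\,d\mu\Big)\le\Pi .
$$
Therefore, by Jensen's inequality,
$$
\frac1{n!}\int e^{\mathbb E\ln\Psi-\mathbb E\ln\Pi}\,d\mu^n\le\mathbb E\Big[\frac1{n!\,\Pi}\int\Psi\,d\mu^n\Big]\le1 .
$$
Combined with (3.1), this reads
$$
\ln D_n(e^{2nU^\omega}\mu)\le n\ln n+\sum_j\mathbb E\ln\big(A_n(y_j,\rho_j)+\delta\big)-\mathbb E\ln|\Delta(y)|^2. \tag{3.2}
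$$
The law of $\rho_j$ depends only on the length of its block and the position of $j$ in it. So it belongs to a finite list independent of $n$. By (a), Lemma 3.3 and Fatou's lemma, uniformly in $j$,
$$
\mathbb E\ln\big(A_n(y_j,\rho_j)+\delta\big)\le\int\ln(uf+\delta)\,d\omega+\mathbb E\ln(1+\rho_j^{-1})+o(1).
$$
The sum of $\mathbb E\ln(1+\rho_j^{-1})$ over block $a$ is $2\int_0^{L_a/2}\ln(1+1/v)\,dv\le C\ln L$. Inserting this and Lemma 3.2 in (3.2), we find
$$
\limsup_{n\to\infty}\frac1n\Big(\ln D_n(e^{2nU^\omega}\mu)-n^2I(\omega)\Big)\le\int\ln(uf+\delta)\,d\omega-\mathrm{Ent}(\omega)+C\frac{\ln L}L .
$$
Let $L\to\infty$ and $\delta\downarrow0$. Since $\mathrm{Ent}(\omega)=\int\ln u\,d\omega$, monotone convergence completes the proof. ∎

## 4 Asymptotics for $D_n(e^{-nV}\mu)$

### 4.1 Proof of Theorem 1.1

Denote the expression under the limit in (1.5) by $d_n$.

*Upper bound, when $\mathrm{Ent}(\omega)$ and $\mathrm B(\mu)$ are finite.* By (1.4), $e^{-V}\le e^{-\ell+2U^\omega+\zeta}$. For $\mu^n$-almost every configuration of distinct points, $\sum_i\zeta(z_i)\le\mathrm B(\mu)$. Hence
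$$
D_n(e^{-nV}\mu)\le e^{-n^2\ell+n\mathrm B(\mu)}D_n(e^{2nU^\omega}\mu).
$$
We have $f=uw$ almost everywhere with respect to $\omega$. So Proposition 3.1 gives
$$
\limsup d_n\le\int\ln f\,d\omega+\mathrm B(\mu)=\mathrm{Ent}(\omega)+\mathrm{Sz}(\mu)+\mathrm B(\mu).
$$

*Lower bound, when $\mathrm{Sz}(\mu)>-\infty$.* Take $k\ge0$ disjoint compact subsets $K_1,\dots,K_k$ of $\{\zeta>0\}$, each of positive $\mu$-measure. They are $\omega$-null. In (1.1), keep only the configurations with one point in each $K_i$ and with the other $N=n-k$ points integrated against $w\,d\omega$. This gives
$$
D_n(e^{-nV}\mu)\ge\int_{K_1\times\dots\times K_k}|\Delta(z)|^2e^{-n\sum_iV(z_i)}D_N(g_z\,\omega)\,d\mu^k(z),
$$
where $g_z=we^{-nV}\prod_i|\cdot-z_i|^2$. Note that
$$
\int\ln g_z\,d\omega=\mathrm{Sz}(\mu)-n\int Vd\omega-2\sum_iU^\omega(z_i).
$$
Recall that $U^\omega$ is bounded and $\ell=2I(\omega)+\int Vd\omega$. Proposition 2.1 then yields, uniformly in $z$,
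$$
\ln D_N(g_z\,\omega)-n\sum_iV(z_i)\ge-n^2I_V+n\,\mathrm{Sz}(\mu)+N\int_0^1F_NS+n\sum_i\zeta(z_i)-O(1).
$$
By (2.1) and Lemma 2.2,
$$
\liminf d_n\ge\mathrm{Ent}(\omega)+\mathrm{Sz}(\mu)+\sum_i\inf_{K_i}\zeta .
$$
The supremum of the last sum over all choices of the $K_i$ is at least $\mathrm B(\mu)$. Indeed, we may take the $K_i$ to be atoms. If the non-atomic part of $\mu$ charges some set $\{\zeta>\epsilon\}$ with $\epsilon>0$, we may take arbitrarily many $K_i$ inside that set.

The two bounds together cover every case in which the right hand side of (1.5) is defined. ∎

### 4.2 Proof of Corollary 1.2

The relation between entropy and critical values is classical, see [JM]. We include the argument.

Suppose first that $E$ has finitely many gaps, with endpoints $a_j,b_j$. The function $\int\frac{z'+z}{z'-z}d\omega_E(z')$ has opposite real boundary values $\pm u$ on $E$. Its square is rational, with simple poles at the endpoints, and equals $1$ at infinity. It vanishes at the point $c_j$ of each gap where $G$ is maximal. Thus
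$$
u(z)=\prod_j\frac{|z-c_j|}{|z-a_j|^{1/2}|z-b_j|^{1/2}} .
$$
Since $\int\ln|z-c|\,d\omega_E(z)=G(c)+\ln\operatorname{cap}E$, we get $\mathrm{Ent}(\omega_E)=\sum_jg_j$.

In general, let $E_k$ be the circle with the first $k$ gaps removed, and attach an index $k$ to the corresponding objects. Then $G_k\uparrow G$ and $\omega_k\to\omega_E$ weakly. Lower semicontinuity of the entropy gives $\mathrm{Ent}(\omega_E)\le\sum_jg_j$. On the other hand, $\omega_E$ is the balayage of $\omega_k$ onto $E$, so $\omega_E\ge\omega_k$ on $E$. If the entropy is finite, it follows that
$$
\mathrm{Ent}(\omega_E)\ge\int\ln u_k\,d\omega_E=\sum_{j\le k}G(c_{j,k})\ge\sum_{j\le k}G_k(c_{j,k}).
$$
The last sum increases to $\sum_jg_j$.

Now let $V=0$ on $E$ and $V=x$ on the gaps, with $x_c\le x\le\infty$. Then $V\ge2G$ on $\mathbb T$, with equality on $E$. These are the variational conditions for $\omega_E$, so $\omega=\omega_E$ and $I_V=-\ln\operatorname{cap}E$. Apply (1.6) with $x=x_c$ and with $x=\infty$. Since $D_n(f_s\,dm)$ increases with $s$, we obtain (1.7).

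If $x<x_c$, let $\sigma$ be the uniform probability measure on an arc where $2G>x$, and put $\nu=(1-\epsilon)\omega_E+\epsilon\sigma$. For small $\epsilon>0$,
$$
I(\nu)+\int Vd\nu=I(\omega_E)+\epsilon\int(x-2G)\,d\sigma+O(\epsilon^2)<I(\omega_E).
$$
The measure $\nu$ has finite entropy, and $e^{-nV}dm\ge e^{-nV}(d\nu/dm)^{-1}d\nu$. Proposition 2.1 applied to $\nu$ proves the last assertion. ∎

### 4.3 Proof of Theorem 1.6

Let $\mathbb Q_n$ be the law of $(Q(t_j))_j$ under the CUE, and let $g=we^{-nV}$. The density of $\mathbb Q_n$ with respect to $\mathbb P_n$ is $D_n(e^{-nV}f\,dm)$ divided by the exponential in (2.3). So the relative entropy is
$$
H(\mathbb Q_n|\mathbb P_n)=\ln D_n(e^{-nV}f\,dm)+n^2I_V-n\,\mathrm{Sz}(f\,dm)-n\int_0^1F_nS .
$$
By Theorem 1.1, (2.1) and Lemma 2.2, this is $o(n)$.

We pass from entropy to a coupling in the manner of Marton [Ma]. Let $\Theta$ be a function of the configuration which is $1$-Lipschitz for the total variation distance between counting measures. The process $\mathbb P_n$ is determinantal, and its kernel is an orthogonal projection of rank $n$. For such processes, Pemantle and Peres [PP, Section 3] proved that
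$$
\mathbb P_n\big(|\Theta-\mathbb E\Theta|\ge a\big)\le Ce^{-ca^2/n},
$$
with absolute constants $C,c>0$. Hence $\mathbb E\exp\big(\frac c{2n}(\Theta-\mathbb E\Theta)^2\big)\le1+C$. The entropy inequality gives
$$
\frac c{2n}\big(\mathbb E_{\mathbb Q_n}\Theta-\mathbb E_{\mathbb P_n}\Theta\big)^2\le H(\mathbb Q_n|\mathbb P_n)+\ln(1+C)=o(n).
$$
Kantorovich–Rubinstein duality holds for lower semicontinuous metrics on Polish spaces [Vi, Theorem 1.14]. It provides a coupling of $\mathbb P_n$ and $\mathbb Q_n$ with expected total variation distance $o(n)$. Applying $\Lambda$ gives (1.9).

Fix $r>0$. Let $p_n(x)$ be the probability that the two configurations in (1.9) differ somewhere within distance $r/n$ of $\Lambda(x)$. By (1.9), $\int p_n\,d\omega\to0$. Every subsequence therefore has a further subsequence along which $p_n(x)\to0$ for all $r$ and $\omega$-almost all $x$. At such $x$, the process $\{n(\Lambda(x_j)-\Lambda(x))\}$ tends to the sine process, because the CUE does. Since $\Lambda$ is monotone and $\Lambda'(x)=u(x)>0$ almost everywhere with respect to $\omega$, the same holds for $\{nu(x)(x_j-x)\}$.

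Finally, let $V'\in L^2$. Comparing $\omega$ with its Poisson average at radius $r<1$ in the minimization problem gives
$$
\sum_{k\ne0}\frac{1-r^{2|k|}}{2|k|}|\widehat\omega_k|^2\le\sum_{k\ne0}(1-r^{|k|})|\widehat V_k||\widehat\omega_k| .
$$
Apply the Cauchy–Schwarz inequality with weights $(1-r^{|k|})/|k|$, divide by $1-r$, and let $r\to1$. We obtain $\sum_{k\ne0}|\widehat\omega_k|^2\le4\sum_kk^2|\widehat V_k|^2$. So $u\in L^2$, and the entropy is finite. ∎

### 4.4 Proof of Theorem 1.7

Let $\epsilon>0$ be a regular value of $G$. The domain $\Omega=\{G>\epsilon\}\cup\{\infty\}$ is bounded by a finite union $\Gamma$ of analytic Jordan curves. Its Green function is $G-\epsilon$, and $\operatorname{cap}\Gamma=e^\epsilon\operatorname{cap}E$. The equilibrium measure of $\Gamma$ is $d\omega=|\nabla G|\,|dz|/(2\pi)$.

Parametrize the curves one after another by a piecewise analytic map $q:[0,1)\to\Gamma$ with $|q'|=2\pi/|\nabla G|$. This map sends Lebesgue measure to $\omega$. The points $t$ for which $q$ jumps in $[t,t+h]$ have measure $O(h)$, and they contribute at least $-O(h\ln\frac1h)$ to $S(h)$. Thus
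$$
\liminf_{h\to0}S(h)\ge\int\ln|\nabla G|\,d\omega .
$$

The function $2\partial_zG$ is holomorphic in $\Omega$ and behaves like $1/z$ at infinity. Let $c$ run over its finite zeros in $\Omega$, and let $G_\Omega(\cdot,c)$ be the Green function of $\Omega$ with pole at $c$. Then
$$
\ln|\nabla G|+G-\epsilon+\sum_cG_\Omega(\cdot,c)
$$
is harmonic in $\Omega$ and equals $\ln|\nabla G|$ on $\Gamma$. Evaluating it at infinity gives
$$
\int\ln|\nabla G|\,d\omega=-\ln\operatorname{cap}\Gamma+\sum_c(G(c)-\epsilon).
$$
Proposition 2.1 with $g=1$, together with (2.1), now yields
$$
\liminf_{n\to\infty}\frac1n\ln\frac{D_n(\omega)}{(\operatorname{cap}\Gamma)^{n(n-1)}}\ge\sum_c(G(c)-\epsilon).
$$

By the Bernstein–Walsh inequality, the $k$-th Chebyshev polynomial of $E$ is bounded on $\Gamma$ by $W_k(E)(\operatorname{cap}\Gamma)^k$. Since $P_k$ has the least $L^2(\omega)$-norm among monic polynomials of degree $k$, (1.1) gives
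$$
D_n(\omega)\le(\operatorname{cap}\Gamma)^{n(n-1)}\prod_{k<n}W_k(E)^2 .
$$
Letting $\epsilon\downarrow0$ proves (1.10). The equivalence for real sets follows from (1.10) and the bound of [CSZ1] quoted above. ∎

## 5 Asymptotics for the Cantor measure

We now prove Theorem 1.5. Write $\omega=\omega_E$. A *cylinder* is a closed interval $J$ from the construction of $E$. It has generation $k(J)$, length $|J|=3^{-k(J)}$, centre $c_J$ and mass $\mu(J)=2^{-k(J)}$. Disjoint cylinders $J,K$ are at distance at least $\max(|J|,|K|)$. The set $E$ is regular, so $U^\omega=I(\omega)=-\ln\operatorname{cap}E$ on $E$.

For a compactly supported signed measure $\nu$ of total mass zero, with $|\nu|$ of finite energy, we use
$$
I(\nu)=\frac1{2\pi}\int_{\mathbb C}|\nabla U^\nu|^2=\text{const}\int_{\mathbb R^2}\frac{|\widehat\nu(\xi)|^2}{|\xi|^2}\,d\xi . \tag{5.1}
$$

### 5.1 Cells of harmonic measure $1/n$

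Let $T:E\to E$ be the expanding map with branches $3x$ and $3x-2$. We use the following theorem of Carleson and Makarov–Volberg [Ca, MV, Vo]: there is a Hölder continuous function $\varphi$ on $E$ such that $\omega(TA)=\int_Ae^\varphi d\omega$ whenever $T$ is injective on the Borel set $A$.

Put $\varphi_i=\sum_{l<i}\varphi\circ T^l$. By bounded distortion, uniformly in $J$,
$$
-\ln\omega(J)=\varphi_{k(J)}+O(1)\quad\text{on }J\cap E. \tag{5.2}
$$
Also, the image of $\omega|_J/\omega(J)$ under $T^{k(J)}$ has a density with respect to $\omega$ whose Hölder norm is bounded uniformly in $J$. The exponential convergence in the Ruelle–Perron–Frobenius theorem [Bo] then gives a constant $\eta$ such that, uniformly in $J$ and $i$,
$$
\frac1{\omega(J)}\int_J\varphi_i\circ T^{k(J)}\,d\omega=i\eta+O(1). \tag{5.3}
$$
By (5.2) and the ergodic theorem, $\eta=\dim\omega\cdot\ln3$. By (5.2) again, there is $c>0$ such that each child $J'$ of a cylinder $J$ satisfies
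$$
c\le\omega(J')/\omega(J)\le1-c. \tag{5.4}
$$

For $n\ge2$, call the maximal cylinders $K$ with $n\omega(K)\le1$ *cells*. They partition $E$ and satisfy $n\omega(K)\ge c$. Let $\mathcal T$ be the set of cylinders of generation at least $1$ which contain a cell. Both the number of cells and $\#\mathcal T$ are $O(n)$.

Let $\bar k=\sum_K\omega(K)k(K)$, summed over the cells. For large $i$, we evaluate $\int\varphi_i\,d\omega$ in two ways: by (5.3) with $J=[0,1]$, and by (5.2) and (5.3) on each cell. This gives $i\eta=\ln n+(i-\bar k)\eta+O(1)$. Putting $a=\ln\frac32$, we conclude that
$$
a\bar k=\gamma\ln n+O(1). \tag{5.5}
$$

Given cells $K_1,\dots,K_n$, possibly repeated, define
$$
q_J=\#\{i:K_i\subset J\}-n\omega(J),\qquad J\in\mathcal T.
$$
A cell $K$ lies in exactly $k(K)$ members of $\mathcal T$. Therefore
$$
\sum_ik(K_i)=n\bar k+\sum_{J\in\mathcal T}q_J. \tag{5.6}
$$

### 5.2 Upper bound

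Let $x_i\in K_i\cap E$. Following Onsager's smearing argument, let $\sigma_i$ be the uniform probability measure on the circle with centre $x_i$ and radius $r_i=|K_i|/6$. By subharmonicity of the logarithm,
$$
\ln|\Delta(x)|^2\le-I\Big(\sum_i\sigma_i\Big)+\sum_i\ln\frac1{r_i}.
$$
By (5.4),
$$
I(\omega)-\int U^\omega d\sigma_i=\int\ln_+\frac{r_i}{|x_i-y|}\,d\omega(y)\le\ln3\sum_{J:\,x_i\in J\subset K_i}\omega(J)=O(1/n).
$$
With $\nu=\sum_i\sigma_i-n\omega$, it follows that
$$
I\Big(\sum_i\sigma_i\Big)\ge n^2I(\omega)+I(\nu)-O(n).
$$

The annuli $\{\frac23|J|<|z-c_J|<|J|\}$, $J\in\mathcal T$, are pairwise disjoint. The annulus of $J$ does not meet the support of $\nu$, and it encloses the charge $q_J$. By Gauss' law and the Cauchy–Schwarz inequality, the integral of $|\nabla U^\nu|^2$ over it is at least $2\pi a\,q_J^2$. Hence $I(\nu)\ge a\sum_Jq_J^2$ by (5.1).

Since $\mu(K)/|K|=e^{ak(K)}$, we obtain from (5.6) that
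$$
\ln\int_{K_1\times\dots\times K_n}|\Delta|^2d\mu^n\le-n^2I(\omega)+an\bar k+a\sum_{J\in\mathcal T}(q_J-q_J^2)+O(n).
$$
The last sum is at most $\#\mathcal T/4$. The number of sequences $(K_1,\dots,K_n)$, divided by $n!$, is $e^{O(n)}$. Thus
$$
\ln D_n(\mu)\le-n^2I(\omega)+an\bar k+O(n). \tag{5.7}
$$

### 5.3 Lower bound

**Lemma 5.1.** *If $\nu$ is a signed measure on $E$ of total mass zero, with $|\nu|$ of finite energy, then $I(\nu)\le C\sum_J\nu(J)^2$, where the sum runs over all cylinders.*

*Proof.* Let $\lambda_J$ be the uniform probability measure on the circle $|z-c_J|=\frac34|J|$, and let $\widehat J$ be the parent of $J$. Since $\nu$ has total mass zero,
$$
\nu_l:=\sum_{k(J)=l}\nu(J)\lambda_J=\sum_{1\le k(J)\le l}\nu(J)(\lambda_J-\lambda_{\widehat J}).
$$
Let $\Omega_J$ be the domain bounded by the circle of $J$ and the circles of its two children. These domains are pairwise disjoint and similar to each other. By the trace and Poincaré inequalities, and scale invariance,
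$$
\Big|\int U^{\nu_l}\,d(\lambda_J-\lambda_{\widehat J})\Big|\le C\|\nabla U^{\nu_l}\|_{L^2(\Omega_{\widehat J})}.
$$
Summing over $J$ and using (5.1), we get $I(\nu_l)\le C\big(\sum_J\nu(J)^2\big)^{1/2}I(\nu_l)^{1/2}$. Finally, $\nu_l\to\nu$ weakly, so $I(\nu)\le\liminf I(\nu_l)$ by (5.1) and Fatou's lemma. ∎

Order the cells from left to right, and split $[0,n)$ into consecutive half-open intervals of lengths $n\omega(K)$. Each of these contains at most one integer. Select the $n$ cells $K_1,\dots,K_n$ whose interval contains one. They are distinct, and $|q_J|\le1$ for all $J\in\mathcal T$.

Let $\mu_i=\mu|_{K_i}/\mu(K_i)$ and $\nu=\sum_i\mu_i-n\omega$. The cylinders in $\mathcal T$ contribute $O(n)$ to $\sum_J\nu(J)^2$. By (5.4), the descendants of any one cell contribute $O(1)$. So $I(\nu)=O(n)$ by Lemma 5.1. Since $U^\omega$ is constant on $E$,
$$
I\Big(\sum_i\mu_i\Big)=n^2I(\omega)+I(\nu)=n^2I(\omega)+O(n).
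$$

We have $D_n(\mu)\ge\int_{K_1\times\dots\times K_n}|\Delta|^2d\mu^n$. Jensen's inequality gives
$$
\ln D_n(\mu)\ge\sum_i\ln\mu(K_i)+\sum_iI(\mu_i)-I\Big(\sum_i\mu_i\Big).
$$
By self-similarity, $\ln\mu(K_i)+I(\mu_i)=a\,k(K_i)+I(\mu)$. Using (5.6), we conclude that
$$
\ln D_n(\mu)\ge-n^2I(\omega)+an\bar k-O(n).
$$
Together with (5.7) and (5.5), this proves Theorem 1.5. ∎
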